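# Analytic surgery at a point of contact: a proof of the proximity force approximation and its first two corrections

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two smooth bodies in $\mathbb R^3$ approach a nondegenerate contact as their separation $\varepsilon$ tends to $0$. We prove a surgery formula for their relative zeta function, for Dirichlet, Neumann and Maxwell fields. It gives the Casimir energy as
$$E(\varepsilon)=a_0\varepsilon^{-2}+a_1\varepsilon^{-1}-b\,\varepsilon^{-1/2}+O(\log 1/\varepsilon),$$
and the expansion may be differentiated to give the force. The first term is Derjaguin's proximity force approximation. The second is the term predicted by the derivative expansion. The third is nonlocal and comes from an explicit Schrödinger operator on the tangent plane. We show that $b>0$ at every such contact for the Neumann and Maxwell fields.

## 1. Introduction

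Kirsten and Loya [KL] set out to learn how the Casimir energy changes when a configuration degenerates. They obtained surgery formulas for the zeta function when a product cylinder is stretched and the cross-sectional operator is invertible.

We treat the degeneration used in Casimir experiments, in which two curved bodies come into contact. There is no product structure. For the Neumann and Maxwell fields the cross-section of the gap also has a zero mode.

### Setting

Write points of $\mathbb R^3$ as $(x,z)\in\mathbb R^2\times\mathbb R$. Let $K_1,K_2$ be closures of bounded smooth domains. We also allow $K_1=\{z\le0\}$. Assume $K_1\cap K_2=\{0\}$, and that near $0$
$$K_1=\{z\le f_1(x)\},\qquad K_2=\{z\ge f_2(x)\},\qquad f_i(0)=0,\quad\nabla f_i(0)=0 .$$
Put $Q_i=\operatorname{Hess}f_i(0)$, and assume that $Q=Q_2-Q_1$ is positive definite. No convexity or symmetry is assumed. For small $\varepsilon>0$ let
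$$\Sigma_1=\partial K_1,\quad \Sigma_2=\partial K_2+(0,\varepsilon),\quad h=\varepsilon+f_2-f_1,\quad q(x)=\tfrac12\,x\cdot Qx .$$

On an open set $U$, let $d$ be the $L^2$ closure of the exterior derivative on compactly supported forms, and let $D=d+d^*$. The complements of $\Sigma_1\cup\Sigma_2$, $\Sigma_1$, $\Sigma_2$ and $\emptyset$ give four self-adjoint operators on one Hilbert space. Write
$$[\psi(D)]=\psi(D_{12})-\psi(D_1)-\psi(D_2)+\psi(D_\emptyset).$$
Let $\Pi_k$ be the projection onto $k$-forms, and let $\Delta=\sum\partial_j^2$. The three fields are specified by the following data.

| Field | $\Pi$ | $\nu$ | $\iota$ | $V[h]$ |
|---|---|---|---|---|
| Dirichlet | $\Pi_0$ | 1 | $1$ | none |
| Neumann | $\Pi_3$ | 1 | $-1$ | $h^{-1/2}\Delta h^{1/2}$ |
| Maxwell (perfect conductors) | $\Pi_1-\Pi_0$ | 2 | $0$ | $h^{1/2}\Delta h^{-1/2}$ |

In the last row, subtracting $\Pi_0$ removes the longitudinal modes. For $-1<\operatorname{Re}s<0$ define
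$$\zeta_\varepsilon(s)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}\operatorname{Tr}\Pi[e^{-tD^2}]\,dt,\qquad E(\varepsilon)=\tfrac12\zeta_\varepsilon(-\tfrac12).$$
This is the heat-kernel form of the relative trace and Casimir energy of [HSW, HS, SW], with $\hbar=c=1$. Convergence is proved in §3.

For the Neumann and Maxwell fields let $V=V[1+q]$ and $P=-\Delta+V$ on $\mathbb R^2$. Set
$$\vartheta(t)=\int_{\mathbb R^2}\Big(e^{-tP}(x,x)-\frac{1-tV(x)}{4\pi t}\Big)dx,\qquad Z(s)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}\vartheta(t)\,dt .$$
Both integrals converge absolutely (§5). For the Dirichlet field set $\vartheta=Z=0$.

### Results

Let $\zeta_R$ be the Riemann zeta function. With $p=s-\frac12$, define
$$A(s)=\frac{\nu\,\pi^{1-2s}\zeta_R(2s-2)}{4(s-1)},$$
$$B(s)=\frac{1-p}{3}A(s)-\frac{\nu\,\pi^{-1-2s}\zeta_R(2s)}{4(s-1)}\Big(\iota p^2+\frac{p(p-1)(2p-1)}6\Big).$$

**Theorem A (surgery formula).** Fix a small $x_*>0$ and an $s$ with $-1<\operatorname{Re}s<0$. As $\varepsilon\to0$,
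$$\zeta_\varepsilon(s)=\int_{|x|<x_*}h^{2s-2}\Big\{A(s)\big(1+(\tfrac32-s)\nabla f_1\!\cdot\!\nabla f_2\big)+B(s)|\nabla h|^2\Big\}dx+Z(s)\,\varepsilon^{s}+\mathcal R(\varepsilon),$$
where $|\mathcal R|+|\varepsilon\,\partial_\varepsilon\mathcal R|=O(\varepsilon^{2\operatorname{Re}s+1}+\log1/\varepsilon)$.

**Theorem B (energy and force).** Let $h_3,h_4$ be the cubic and quartic Taylor terms of $f_2-f_1$. Let $X$ be a centred Gaussian vector with covariance $Q^{-1}$. Put
$$\beta=\frac23-\frac{10(1-\iota)}{\pi^2},\qquad a=\beta\operatorname{tr}Q+2\operatorname{tr}(Q_1Q^{-1}Q_2)+\mathbb E\big[\tfrac12h_3(X)^2-h_4(X)\big],$$
$$b=\frac1{4\sqrt\pi}\int_0^\infty t^{-3/2}\vartheta(t)\,dt .$$
Then
$$\boxed{\,E(\varepsilon)=-\frac{\nu\pi^3}{1440\sqrt{\det Q}}\Big(\frac1{\varepsilon^2}+\frac a\varepsilon\Big)-\frac b{\sqrt\varepsilon}+O\Big(\log\frac1\varepsilon\Big).}$$
The force $-E'(\varepsilon)$ is obtained by termwise differentiation, with error $O(\varepsilon^{-1}\log1/\varepsilon)$. For the Neumann and Maxwell fields, $b>0$.

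For a perfectly conducting sphere of radius $R$ above a perfectly conducting plane, this reads
$$E=-\frac{\pi^3R}{720\varepsilon^2}\Big[1+\Big(\frac13-\frac{20}{\pi^2}\Big)\frac\varepsilon R+\frac{720\,b_0}{\pi^3}\Big(\frac\varepsilon R\Big)^{3/2}+O\Big(\frac{\varepsilon^2}{R^2}\log\frac R\varepsilon\Big)\Big].$$
Here $b_0>0$ is the value of $b$ for the potential $V=(|x|^2-4)/(|x|^2+2)^2$.

### Previous results and what is new

*Rigorous theory.* The relative Casimir energy was constructed, and identified with a boundary determinant, by Hanisch, Strohmaier and Waters [HSW] (Dirichlet), Strohmaier and Waters [SW] (Maxwell), and Hofmann and Strohmaier [HS] (Neumann). These results concern a fixed separation.

*The first two terms.* The leading term comes from Derjaguin's approximation of 1934 [De]. For cylinders and spheres, the first correction was obtained by formal asymptotic evaluation of scattering series [Bo, TBN]. Fosco, Lombardo and Mazzitelli [FLM] proposed a derivative expansion for general shapes. Bimonte, Emig, Jaffe and Kardar [BEJK] postulated it for two surfaces and found the Neumann and Maxwell values of $\beta$. They noted that its validity "remains to be verified".

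*The third term.* Schoger, Spreng, Ingold and Maia Neto [SSIM] found a half-integer power for conducting spheres, by numerical and asymptotic calculations. Fosco and Mazzitelli [FM] recently used effective field theory to trace such terms to the Neumann zero mode and the potential $h^{-1/2}\Delta h^{1/2}$. They computed the coefficient for a cylinder and a plane, where the Maxwell problem splits into scalar problems.

*What is new.* To my knowledge, even the leading term had not been proved for general conductors. We prove all three terms, with an error bound, for arbitrary shapes and for both energy and force. I have also not found the Maxwell coefficient $b$ for a point contact in the literature. It involves the weight $h^{-1}$ of a parallel-plate transmission line, whereas the Neumann coefficient involves the weight $h$. We do not treat dispersive materials or positive temperature.

The proof decomposes the zeta function into length scales $r$, using finite propagation speed. At each scale we expand the trace in the metric, with estimates that are uniform in the thinness of the gap.

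## 2. Tools

The symbols $\lesssim$ and $\asymp$ hide constants independent of $\varepsilon$, $r$ and $x$. We write $\mathbb D_R=\{y\in\mathbb R^2:|y|<R\}$ and $\langle\lambda\rangle=(1+|\lambda|^2)^{1/2}$.

### 2.1 A test function with finite range

Let $\varphi(\lambda)$ be the multiple of $\int_{-1}^1(1-\tau^2)^{100}\cos(\tau\lambda)\,d\tau$ with $\varphi(0)=1$. It and all its derivatives are $O(\langle\lambda\rangle^{-101})$.

The integral $\int_0^\infty(\rho^2-\tau^2)_+^{100}\rho e^{-\rho^2/4}d\rho$ is a constant times $e^{-\tau^2/4}$. Hence
$$e^{-\lambda^2}=\int_0^\infty\varphi(\rho\lambda)\,w(\rho)\,d\rho,\qquad w(\rho)=\text{const}\cdot\rho^{202}e^{-\rho^2/4}.\tag{1}$$
Put $c(s)=2\Gamma(s)^{-1}\int_0^\infty\rho^{-2s}w\,d\rho$. For $\lambda>0$ and $0<\operatorname{Re}s<10$, (1) gives
$$c(s)\int_0^\infty r^{2s-1}\varphi(r\lambda)\,dr=\lambda^{-2s}.\tag{2}$$

Multiplication by a bounded Lipschitz function $\psi$ preserves the domain of $D$, and $\|[D,\psi]\|\le\sup|d\psi|$. So $e^{i\tau D}$ has propagation speed at most $1$. As in [CGT], the kernel of $\varphi(rD)$ at a point depends only on the geometry in a neighbourhood of the closed $r$-ball about that point. We call this *locality*. The kernels are continuous in the interior by elliptic regularity.

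### 2.2 Varying the inner product

Let $d$ be a closed, densely defined operator with $d^2=0$, as in [BL], and let $D=d+d^*$. Say that $D$ satisfies a *Weyl bound* if its spectrum is discrete, with at most $C(1+\lambda)^3$ eigenvalues in $[-\lambda,\lambda]$.

The nonzero eigenvalues are, up to sign, the singular values of $d$ on the quotient by $\ker d$. The kernel of $D$ is isomorphic to the cohomology. By min–max, passing to a uniformly equivalent inner product therefore preserves Weyl bounds and spectral gaps up to constants [Do]. In particular, a Weyl bound holds on any bi-Lipschitz image of a bounded smooth domain.

**Lemma 1.** Let $\langle u,v\rangle_\theta=\langle M(\theta)u,v\rangle$ be inner products, with $M$ norm-smooth in $\theta\in\mathbb R^k$ and $M(0)=1$. Let $D(\theta)=d+d^*_\theta$. Assume that

* $D(0)$ satisfies a Weyl bound and has no spectrum in $(-\Lambda,\Lambda)$, where $\Lambda\ge0$;
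* $\|\partial^\alpha M(0)\|\le C\gamma^\alpha$ for $|\alpha|\le8$, where $\gamma=(\gamma_1,\dots,\gamma_k)$.

Then $\varphi(D(\theta))$ is $C^8$ in trace norm near $0$, and
$$\big\|\partial^\alpha\varphi(D(\theta))|_{\theta=0}\big\|_1\le C'\gamma^\alpha(1+\Lambda)^{-4}\qquad(|\alpha|\le8).$$
The constant $C'$ depends only on $k$ and the constants in the hypotheses. We call $\gamma_i$ the *weight* of $\theta_i$.

*Proof.* Give $W=\operatorname{dom}d$ the graph norm. This space does not depend on $\theta$. The equation $(D(\theta)-z)u=f$ is equivalent to its mixed formulation (cf. [LS]): $u\in W$ and
$$\langle du,v\rangle_\theta+\langle u,dv\rangle_\theta-z\langle u,v\rangle_\theta=\langle f,v\rangle_\theta\quad\text{for all }v\in W.\tag{3}$$
The left side defines an operator $W\to W^*$ that is linear in $M(\theta)$.

At $\theta=0$, $W$ is the orthogonal sum of $\ker D$ and of planes spanned by $L^2$ unit vectors $e,e'$ with $de=\lambda e'$. In the graph-orthonormal basis $e/\langle\lambda\rangle,\ e'$, the operator has matrix
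$$\begin{pmatrix}-z\langle\lambda\rangle^{-2}&\lambda\langle\lambda\rangle^{-1}\\ \lambda\langle\lambda\rangle^{-1}&-z\end{pmatrix},\qquad\text{with determinant }\frac{z^2-\lambda^2}{\langle\lambda\rangle^2}.$$
So its inverse has norm $\lesssim\langle z\rangle^3|\operatorname{Im}z|^{-2}$. Differentiating the inverse gives, at $\theta=0$,
$$\|\partial^\alpha(D(\theta)-z)^{-1}\|\lesssim\gamma^\alpha\big(\langle z\rangle^4|\operatorname{Im}z|^{-2}\big)^{|\alpha|+1}.$$

Use a partition of unity to write $\varphi=\sum_{j\in\mathbb Z}\varphi_j$, with $\varphi_j$ supported in $[j-1,j+1]$. The Helffer–Sjöstrand formula [DS, Ch. 8] gives $\|\partial^\alpha\varphi_j(D(\theta))\|\lesssim\gamma^\alpha\langle j\rangle^{36-101}$ at $\theta=0$.

For all $\theta$ near $0$, the operator $\varphi_j(D(\theta))$ has rank $O(\langle j\rangle^3)$. So do its finite differences, and hence its derivatives. Passing to the trace norm therefore costs only a factor $O(\langle j\rangle^3)$. The terms with $|j|+1<\Lambda$ vanish near $\theta=0$. Summing over $j$ proves the lemma. ∎

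By (3), a derivative of order $j$ depends only on the $j$-jet of $M$, and a first derivative is linear in $M'(0)$.

### 2.3 Thin slabs

On $\mathbb D_R\times(0,1)$ consider the metrics
$$g[H,v]=|dy|^2+\big(H(y)\,du+v(y,u)\cdot dy\big)^2 .$$
The Euclidean region between graphs $g_1<g_2$ is the case $H=g_2-g_1$, $v=\nabla g_1+u\nabla H$. Waves move with speed at most $1$ in $y$. Relative to $g[H_0,v_0]$, the inner product of $g[H,v]$ is multiplication by a smooth matrix function of
$$H/H_0\quad\text{and}\quad v-(H/H_0)v_0.\tag{4}$$
All weights below are read off from (4).

Expand forms as $\sum_n\big(\sin(n\pi u)\,\alpha_n+\cos(n\pi u)\,du\wedge\beta_n\big)$, where $\alpha_n,\beta_n$ are forms on $\mathbb D_R$. This splits the complex into subcomplexes, which are orthogonal when $v=0$. Let $\mathcal H^0$ be the part $n=0$, and $\mathcal H^+$ the sum of the others.

For $v=0$, $\mathcal H^0$ is the de Rham complex of the disc with weight $H^{-1}$, shifted up by one degree. Its quadratic forms are:

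* for $\beta$ a function, $\int H^{-1}|\nabla\beta|^2$ on $H^1_0$, in $L^2(H^{-1}dy)$;
* for $\beta=Hf\,dy_1\wedge dy_2$, $\int H|\nabla f|^2$ on $H^1$, in $L^2(H\,dy)$.

Conjugating by $H^{\pm1/2}$ shows that the part of $D^2|_{\mathcal H^0}$ selected by $\Pi$ is $-\Delta+V[H]$ in the interior. For the Dirichlet field this part is absent. The operator on $\mathcal H^0$ is unchanged if $H$ is multiplied by a constant.

**Lemma 2.** Fix $R$. Suppose $H\asymp\eta\,(e+|y|^2)$ and $|v|\lesssim1$, where $0<e\le1$ and $0<\eta\lesssim1$. Then $D$ satisfies a Weyl bound. If $v=0$, then $D|_{\mathcal H^+}$ has no spectrum in $(-c/\eta,c/\eta)$. The constants are independent of $e$ and $\eta$.

*Proof.* By equivalence of inner products we may take $v=0$ and $H=c'\eta(e+|y|^2)$, with $c'$ so small that $|\nabla H|\le1/100$.

For $n\ge1$ use the unitary variables $\omega=(H^{1/2}\alpha_n,H^{-1/2}\beta_n)/\sqrt2$. Let $D'$ be the operator of the flat disc and $m=n\pi/H$. Then $D$ acts as $\begin{pmatrix}D'&m\\m&-D'\end{pmatrix}$ plus a multiplication operator bounded pointwise by $|\nabla H|/H\le m/100$. The cross term in the square of this matrix is bounded by $|\nabla m|\le m^2/100$. Thus
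$$\|D\omega\|^2\gtrsim\|D'\omega\|^2+n^2\eta^{-2}\|\omega\|^2 .$$
This proves both claims on $\mathcal H^+$.

On $\mathcal H^0$ the two scalar forms become, after conjugation,
$$\int|\nabla\psi|^2+\frac{|y|^2-2e}{(e+|y|^2)^2}|\psi|^2,\qquad \int|\nabla\psi|^2+\frac{|y|^2+2e}{(e+|y|^2)^2}|\psi|^2-\frac R{e+R^2}\int_{\partial\mathbb D_R}|\psi|^2 .$$
The second is at least $\frac12\|\nabla\psi\|^2-C\|\psi\|^2$.

For the first, transport the Poincaré inequality from $S^2$ by stereographic projection. It gives $\int|\nabla\psi|^2\ge8\int e(e+|y|^2)^{-2}|\psi|^2$ on a subspace of codimension one. On that subspace the first form is at least $\frac34\|\nabla\psi\|^2$.

Both forms therefore satisfy uniform Weyl bounds. The middle degree has no kernel, and its spectrum is the union of the two nonzero scalar spectra. ∎

**Lemma 3.** Let $\chi(y)$ be bounded, and let $F(\kappa)=\operatorname{Tr}\Pi\chi\varphi(D)$ for the metric $g[H,\kappa v]$. Let $F^0$ be the same trace for $\mathcal H^0$ at $\kappa=0$. Let $F^+(\kappa)$ be the trace for $\mathcal H^+$ with the restricted inner product. Then $F-F^0-F^+$ and its first derivative vanish at $\kappa=0$.

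*Proof.* The value vanishes by orthogonality. Let $J$ be $1$ on $\mathcal H^0$ and $-1$ on $\mathcal H^+$. It is unitary at $\kappa=0$ and commutes with $d$, $\Pi$ and $\chi$. So the trace is invariant under $M\mapsto JMJ$, and $F'(0)$ depends only on the diagonal blocks of $M'(0)$.

The $\mathcal H^0$ block is zero. Indeed, the volume form does not depend on $\kappa$, and $|du\wedge\beta|^2=H^{-2}(|\beta|^2+\kappa^2|v\wedge\beta|^2)$. ∎

## 3. Large scales

Choose $x_*$ so that on $|x|\le2x_*$ the graph description holds, $|\nabla f_i|\le1/10$, and $h\asymp\varepsilon+|x|^2$. Put $h_q=\varepsilon+q$. On this disc, for $j\ge0$,
$$|\nabla^jh|\lesssim h^{1-j/2},\qquad|\nabla^{j+1}f_i|\lesssim h^{(1-j)/2},\qquad|\nabla^j(h-h_q)|\lesssim h^{(3-j)/2}.\tag{5}$$

Fix small $r_0$ and $\varepsilon_0$, and let $\varepsilon\le\varepsilon_0$. We may assume that $h>4r_0$ for $x_*/2\le|x|\le2x_*$. We may also assume that every point within $r_0$ of both surfaces lies near $0$, over $|x|<x_*/2$. Put
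$$\Theta(r)=\operatorname{Tr}\Pi[\varphi(rD)].$$
By locality, $[\varphi(rD)]$ is supported on the set of points within distance $r$ of both surfaces. In particular it vanishes for $r<c\varepsilon$.

For each of the four operators and each unit ball $K$,
$$\operatorname{Tr}\big(1_K(1+D^2)^{-2}1_K\big)\lesssim1.\tag{6}$$
To see this, convolve $(1+\lambda^2)^{-2}$ with a nonzero, nonnegative Schwartz function whose Fourier transform is supported in $[-r_0,r_0]$. The result $\psi$ satisfies $\psi\asymp(1+\lambda^2)^{-2}$. By locality, the density of $\psi(D)$ at any point is that of the free space, of a single body, or of the gap over $\mathbb D_{x_*}$. The first two geometries are fixed up to translation, and Lemma 2 applies to the third. This proves (6).

For fixed $\varepsilon$, it follows that $[\varphi(rD)]$ has trace norm $O(r^3)$. By (1), $[e^{-tD^2}]$ is trace class, and
$$\operatorname{Tr}\Pi[e^{-tD^2}]=\int_0^\infty\Theta(\rho\sqrt t)\,w(\rho)\,d\rho .$$

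**Lemma 4.** For $r\ge r_0$ we have $|\varepsilon\partial_\varepsilon\Theta|+|r\partial_r\Theta|\lesssim1$. Consequently $|\Theta|\lesssim\log((2+r)/\varepsilon)$.

*Proof.* Both derivatives are generated by vector fields that are supported in a fixed ball $K$ and have uniformly bounded Lipschitz constants.

* For $\varepsilon\partial_\varepsilon$ take $\varepsilon\psi\,\partial_z$. Here $\psi=1$ near the upper body, $\psi=0$ near the lower body, and $|\nabla\psi|\lesssim1/\varepsilon$.
* For $r\partial_r$ take the dilation field, cut off outside a ball containing the bounded bodies. It is tangent to $\{z=0\}$.

Pulling back by the flow fixes the surfaces. It changes the inner product, with $\dot M$ a uniformly bounded multiplication operator supported in $K$.

By locality we may place all four configurations inside one sufficiently large ball. This does not change $\Theta(r)$, and (6) still holds on $K$. The spectra are now discrete.

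Differentiate (3) in an eigenbasis $e_i$ of $D$. The $(i,j)$ entry of the derivative of $\varphi(rD)$ is the divided difference of $\varphi(r\,\cdot)$ at $\lambda_i,\lambda_j$, multiplied by
$$\langle\dot Me_i,de_j\rangle-\langle\dot Md^*e_i,e_j\rangle .$$
Let $E_\lambda$ project onto $\ker(D^2-\lambda^2)$. This space is preserved by $\Pi$, $d$ and $d^*$. On it, $d$ and $d^*$ have norm at most $\lambda$, and the divided differences are $0$ or $\pm r\varphi'(r\lambda)$. So the derivative of each of the four traces is
$$\lesssim\sum_{\lambda>0}|r\lambda\,\varphi'(r\lambda)|\operatorname{Tr}(1_KE_\lambda)\lesssim\operatorname{Tr}\big(1_K(1+D^2)^{-2}1_K\big)\lesssim1 .$$
Integrating from $(\varepsilon_0,r_0)$ gives the bound on $\Theta$. ∎

Fubini's theorem now shows that $\zeta_\varepsilon$ is well defined, and that
$$\zeta_\varepsilon(s)=c(s)\int_0^\infty r^{2s-1}\Theta(r)\,dr.\tag{7}$$

## 4. Small scales

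**Convention.** Every trace estimate in this section also holds after applying $\varepsilon\partial_\varepsilon$ at fixed $r$ and $x$. Indeed, $\varepsilon\partial_\varepsilon h=\varepsilon\le h$, and the slopes do not depend on $\varepsilon$. So $\log\varepsilon$ can be included as one more parameter, of weight $1$, in each use of Lemma 1.

### 4.1 The local expansion

Fix a smooth radial $\chi$ supported in $\mathbb D_1$, with $\int\chi=1$. For $r\le r_0$, $|x|<x_*$ and $|\sigma|\le1$, consider the rescaled profiles over $\mathbb D_3$:
$$g_1^\sigma(y)=\frac{f_1(x+\sigma ry)}r,\qquad g_2^\sigma(y)=\frac{\varepsilon+f_2(x+\sigma ry)}r,\qquad H^\sigma=g_2^\sigma-g_1^\sigma .$$
Thus $\sigma=1$ gives the true geometry and $\sigma=0$ gives parallel plates. Put
$$\eta=h(x)/r,\qquad\delta=h(x)^{1/2},\qquad\mu=r/\delta,\qquad\text{so that}\quad\eta\mu=\delta,\quad\mu\delta=r .$$

Let $k_{12},k_1,k_2,k_\emptyset$ be the diagonal trace densities of $\Pi\varphi(D)$ for these two graphs. Define
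$$R(\sigma)=\iint\chi(y)\,(k_{12}-k_1-k_2+k_\emptyset)\,dy\,dz .$$
By locality, $R=0$ when $\eta\ge4$, and
$$\Theta(r)=r^{-2}\int_{|x|<x_*}R(1)\,dx.\tag{8}$$

Let $F(\sigma,\kappa)=\operatorname{Tr}\Pi\chi\varphi(D)$ for the slab metric $g[H^\sigma,\kappa v^\sigma]$, where $v^\sigma=(\nabla f_1+u\nabla h)(x+\sigma ry)$. The region between the graphs is the case $\kappa=\sigma$.

We have $k_{12}=k_1$ below the lower graph and $k_{12}=k_2$ above the upper graph. Therefore
$$R(\sigma)=F(\sigma,\sigma)-S_1(\sigma)-S_2(\sigma)-k_\emptyset\int\chi H^\sigma dy,\tag{9}$$
where
$$S_1=\iint_{z>g_1^\sigma}\chi\,(k_1-k_\emptyset),\qquad S_2=\iint_{z<g_2^\sigma}\chi\,(k_2-k_\emptyset).$$
The integrand of $S_i$ vanishes beyond vertical distance $2$ from the graph. So $S_i$ is a constant plus a localized trace for the slab $g[4,\nabla g_i^\sigma]$. Each term of (9) is even in $\sigma$, by the reflection $y\mapsto-y$.

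For a function $U(\sigma)$ write
$$\mathcal TU=U(0)+\tfrac12U''(0),\qquad\mathcal EU=U(1)-\mathcal TU .$$
If $U$ is even, then $|\mathcal EU|\le\sup|U''''|$.

By the chain rule, $R''(0)$ is a quadratic form in the $\nabla f_i(x)$ plus a linear form in the $r\nabla^2f_i(x)$, with coefficients depending only on $\eta$. It is invariant under $O(2)$ and under $(f_1,f_2)\mapsto(-f_2,-f_1)$. Hence
$$\mathcal TR=\ell_0(\eta)+\ell_1(\eta)|\nabla h|^2+\ell_2(\eta)\,\nabla f_1\!\cdot\!\nabla f_2+\ell_3(\eta)\,r\Delta h.\tag{10}$$
The functions $\ell_i$ are independent of the bodies and vanish for $\eta\ge4$.

Apply Lemma 1 at a flat slab, giving weight $1$ to $\log\eta$ and weight $1/\eta$ to the Taylor coefficients of the profiles. This gives
$$\ell_0=O(1),\qquad\ell_1,\ell_2=O(\eta^{-2}),\qquad\ell_3=O(\eta^{-1}).\tag{11}$$
The same bounds hold after applying $\eta\partial_\eta$ once or twice.

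### 4.2 The remainder is carried by the zero mode

Let $F^0(\sigma)$ be the trace on $\mathcal H^0$ for $g[H^\sigma,0]$, and put $\mathcal N[h](r,x)=\mathcal EF^0$.

**Proposition 5.** If $h(x)\le4r$, then $R(1)=\mathcal TR+\mathcal N[h]+O(r^2)$.

*Proof.* Consider first the last three terms of (9). We have $\nabla g_i^\sigma=\sigma\nabla f_i(x+\sigma ry)$ and $|x|\lesssim\sqrt r$. The first $\sigma$-derivative of this slope is $O(\sqrt r)$, and the $j$-th is $O(r^{j-1})$ for $j\ge2$. So $\sigma$ has weight $\sqrt r$, and $\mathcal ES_i=O(r^2)$. The volume term contributes $O(r^3)$.

Put $G(\sigma,\kappa)=F(\sigma,\kappa)-F^0(\sigma)$. It remains to show that $\mathcal E$, applied to the even function $G(\sigma,\sigma)$, gives $O(r^2)$.

By (5), $\sqrt h$ is uniformly Lipschitz. So there is $c_1>0$ such that $h\asymp h(x)$ within distance $3r$ of $x$ whenever $\mu\le c_1$.

*Case $\mu\le c_1$.* Here $H^\sigma\asymp\eta$, and Lemma 2 applies with $e=1$. By (4) and (5), $\sigma$ has weight $\mu$ and $\kappa$ has weight $\delta$. Lemma 1 gives
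$$|\partial_\sigma^j\partial_\kappa^kG(\sigma,\kappa)|\lesssim\mu^j\delta^k\qquad(k\ge2).\tag{12}$$
At $\kappa=0$ and for $k\le1$, Lemma 3 lets us replace $G$ by $F^+$. The corresponding operator has spectral gap $c/\eta$, so
$$|\partial_\sigma^j\partial_\kappa^kG(\sigma,0)|\lesssim\eta^4\mu^j\delta^k\qquad(k=0,1).\tag{13}$$

Now let $j+k=4$, and recall that $\delta=\eta\mu\lesssim\mu\lesssim1$. If $k\ge2$, then (12) is $O(\mu^2\delta^2)$. If $k\le1$, Taylor's formula in $\kappa$ gives
$$|\partial_\sigma^j\partial_\kappa^kG(\sigma,\kappa)|\lesssim\eta^4\mu^j\delta^k+\mu^j\delta^2\lesssim\mu^2\delta^2 .$$
So the fourth derivative of $G(\sigma,\sigma)$ is $O(\mu^2\delta^2)=O(r^2)$.

*Case $\mu>c_1$.* Now $|x|\lesssim r$ and $\varepsilon\lesssim r^2$. We bound $G(1,1)$ and the Taylor polynomial separately.

By locality, $G(1,\kappa)$ may be computed on a larger disc of fixed radius, centred at the point of contact. In coordinates centred there,
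$$H\asymp r(e+|y|^2),\qquad e=\min(1,\varepsilon/r^2),\qquad|v|\lesssim r .$$
Lemmas 1–3 give $G(1,0)=O(r^4)$, $\partial_\kappa G(1,0)=O(r^5)$ and $\partial_\kappa^2G(1,\kappa)=O(r^2)$. Thus $G(1,1)=O(r^2)$.

At $\sigma=\kappa=0$ the slab is flat, and (12) and (13) hold there with no restriction on $\mu$. The Taylor polynomial is therefore
$$O(\eta^4+\eta^4\mu^2+\eta^4\mu\delta+\delta^2).$$
This is $O(r^2)$, because $\eta\lesssim r$ and $\eta\mu=\delta\lesssim r$. ∎

The quantity $\mathcal N[h_q]$ is defined for all $r>0$ and $x\in\mathbb R^2$. In estimating it we define $\mu$ using $h_q$, which is comparable to $h$ where both are defined.

**Lemma 6.** We have
$$|\mathcal N[h_q]|\lesssim\frac{\mu^4}{1+\mu^2}\qquad(r>0,\ x\in\mathbb R^2),$$
$$|\mathcal N[h]-\mathcal N[h_q]|\lesssim\frac{\delta\mu^4}{1+\mu^2}\qquad(r\le r_0,\ |x|<x_*).$$

*Proof.* For the Dirichlet field $\mathcal N=0$. Otherwise, $F^0(\sigma)$ is the localized trace for $-\Delta_y+\sigma^2r^2V[h](x+\sigma ry)$. To order $\sigma^2$ this potential is constant. Hence
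$$\mathcal TF^0=c_0-\frac{r^2V[h](x)}{4\pi},\qquad c_0=(2\pi)^{-2}\int_{\mathbb R^2}\varphi(|k|)\,dk.\tag{14}$$
For the second estimate we interpolate by $h_\theta=(1-\theta)h+\theta h_q$.

If $\mu\le c_1$, then by (5) $\sigma$ has weight $\mu$ and $\theta$ has weight $\delta$. So $\partial_\sigma^4F^0=O(\mu^4)$ and $\partial_\theta\partial_\sigma^4F^0=O(\delta\mu^4)$. Both estimates follow.

If $\mu>c_1$, use the larger disc from the previous proof. There $\theta$ has weight $r$, so $F^0(1)=O(1)$ and $\partial_\theta F^0(1)=O(r)=O(\delta\mu)$. By (5), $r^2V[h_q]=O(\mu^2)$ and $r^2(V[h]-V[h_q])=O(\delta\mu^2)$. Now apply (14).

For $h_q$ no restriction on $\eta$ or $r$ is needed, since on $\mathcal H^0$ we may rescale $H$ freely. ∎

Define
$$\vartheta_\varphi(r)=r^{-2}\int_{\mathbb R^2}\mathcal N[1+q](r,x)\,dx .$$
By scaling, $r^{-2}\int\mathcal N[h_q]\,dx=\vartheta_\varphi(r/\sqrt\varepsilon)$. Lemma 6 and its $\varepsilon\partial_\varepsilon$ version give
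$$|\vartheta_\varphi(r)|+|r\vartheta_\varphi'(r)|\lesssim\log(1+r^2).\tag{15}$$

**Proposition 7.** Put $\ell_4=\ell_1-\ell_3'$ and
$$L=\ell_0(\eta)+\ell_4(\eta)|\nabla h|^2+\ell_2(\eta)\,\nabla f_1\!\cdot\!\nabla f_2 .$$
For $0<r\le r_0$,
$$\Theta(r)=r^{-2}\int_{|x|<x_*}L\,dx+\vartheta_\varphi(r/\sqrt\varepsilon)+O\Big(\frac{r^2}{r+\varepsilon}\Big).$$

*Proof.* Integration by parts gives $\int\mathcal TR\,dx=\int L\,dx$. There is no boundary term, since $\eta>4$ at $|x|=x_*$. By (8), the error is the integral of $r^{-2}(\mathcal ER-\mathcal N[h_q])$ over $\mathbb R^2$, with $R$ extended by zero.

The set $\{|x|<x_*,\ h\le4r\}$ has area $O(r)$ and is empty unless $\varepsilon\le4r$. By Proposition 5 and Lemma 6, it contributes
$$\lesssim r+\int\frac{r^2\,dx}{|x|\,(r^2+|x|^2)}\lesssim r .$$
On the complement, $R=0$ and $h_q\gtrsim r+\varepsilon+|x|^2$. That region contributes $\lesssim\int r^2h_q^{-2}dx\lesssim r^2/(r+\varepsilon)$.

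For the $\varepsilon\partial_\varepsilon$ estimate, differentiate under the integral first and then split the domain in the same way. ∎

## 5. The Mellin transform and the nonlocal term

For $\ell\in\{\ell_0,\ell_2,\ell_4\}$ put
$$\hat\ell(s)=c(s)\int_0^\infty r^{2s-3}\ell(1/r)\,dr.\tag{16}$$
By (11) this converges for $\operatorname{Re}s<0$. Replacing $\ell(1/r)$ by $\ell(h/r)$ multiplies it by $h^{2s-2}$.

Insert Proposition 7 into (7). Its error contributes
$$\lesssim\int_0^{r_0}\frac{r^{2\operatorname{Re}s+1}}{r+\varepsilon}\,dr\lesssim\varepsilon^{2\operatorname{Re}s+1}+\log\frac1\varepsilon .$$

For $r\ge r_0$, each of $\Theta(r)$, $\vartheta_\varphi(r/\sqrt\varepsilon)$ and $r^{-2}\int L\,dx$ is $O(\log((2+r)/\varepsilon))$. This follows from Lemma 4, from (15), and from the bound $|L|\lesssim1+r^2/h$ given by (11). So their integrals over $r\ge r_0$ contribute $O(\log1/\varepsilon)$.

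All these bounds also hold after applying $\varepsilon\partial_\varepsilon$. Hence, with $\mathcal R$ as in Theorem A,
$$\zeta_\varepsilon(s)=\int_{|x|<x_*}h^{2s-2}\big(\hat\ell_0+\hat\ell_4|\nabla h|^2+\hat\ell_2\nabla f_1\!\cdot\!\nabla f_2\big)dx+\varepsilon^sc(s)\!\int_0^\infty\! r^{2s-1}\vartheta_\varphi(r)\,dr+\mathcal R.\tag{17}$$

**Lemma 8.** The coefficient of $\varepsilon^s$ in (17) is $Z(s)$. For the Neumann and Maxwell fields, $\vartheta(t)>0$ for all $t>0$.

*Proof.* The Dirichlet case is trivial. In the other cases $V=O(\langle x\rangle^{-2})$ and $\nabla V=O(\langle x\rangle^{-3})$. So $\nabla V$ is integrable with integral zero, and
$$\int\big(V(x+y)-V(x)\big)dx=0,\qquad\int|V(x+y)-V(x)|\,dx\lesssim|y|.\tag{18}$$

Put $n_r(x)=\varphi(r\sqrt P)(x,x)-c_0r^{-2}+V(x)/4\pi$. We claim that $\|n_r\|_{L^1}\lesssim1+r^2$.

To see this, repeat the first estimate of Lemma 6 for $1+q$, with $\chi$ replaced by an arbitrary function on $\mathbb D_1$ bounded by $1$. We lose evenness, so the Taylor remainder is $O(\mu^3)$. The linear term still vanishes, because the potential is $O(\sigma^2)$. Since also $r^3|\nabla V|\lesssim\mu^3$, we obtain
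$$\int_{|x'-x|<r}|n_r(x')|\,dx'\lesssim\mu^3\qquad(\mu\le c_1).$$
The remaining $x$ form a set of area $O(r^2)$. For them the same integral is $O(1+r^2)$, by the bound $F^0(1)=O(1)$. Integrating in $x$ and dividing by $\pi r^2$ proves the claim.

Let $\chi_r=r^{-2}\chi(\cdot/r)$. By (14),
$$r^{-2}\mathcal N[1+q]=\chi_r*n_r-(\chi_r*V-V)/4\pi .$$
Thus $\vartheta_\varphi(r)=\int n_r\,dx$, by (18). Now (1) and Fubini's theorem give
$$\vartheta(t)=\int_0^\infty\vartheta_\varphi(\rho\sqrt t)\,w(\rho)\,d\rho .$$
Together with (15), this proves the first assertion and the absolute convergence of $\vartheta$ and $Z$.

For positivity, let $\mathsf b$ be the Brownian bridge from $0$ to $0$ in time $t$ for the generator $\Delta$. Put $Y_x=\int_0^tV(x+\mathsf b_\tau)\,d\tau$. The Feynman–Kac formula gives $e^{-tP}(x,x)=(4\pi t)^{-1}\mathbb Ee^{-Y_x}$. By (18), $\int(\mathbb EY_x-tV(x))\,dx=0$. Hence
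$$\vartheta(t)=\frac1{4\pi t}\int\mathbb E\big[e^{-Y_x}-1+Y_x\big]\,dx .$$
The integrand is nonnegative. It is not identically zero, because $V(0)=\pm\frac12\operatorname{tr}Q\ne0$. ∎

## 6. The local coefficients

The functions $\ell_i$ are independent of the bodies, so we may compute them on any convenient profiles.

Extend the transform (16) by splitting the integral at $r=1$ and continuing each half meromorphically. Powers of $\eta$ then have transform zero. The last three terms of (9) contribute only polynomials in $\eta$ to the $\ell_i$. We may therefore replace each $\ell_i$ by the corresponding coefficient $\ell_i^F$ of the gap term $F(\sigma,\sigma)$.

### Parallel plates

Up to a constant from the zero mode,
$$\ell_0^F(\eta)=\nu\sum_{n\ge1}\int_{\mathbb R^2}\varphi\Big(\sqrt{|k|^2+\pi^2n^2/\eta^2}\Big)\frac{dk}{(2\pi)^2}.$$
For $\frac32<\operatorname{Re}s<2$, formula (2) gives
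$$\hat\ell_0=\nu\sum_{n\ge1}\psi_n=A(s),\qquad\psi_n:=\int_{\mathbb R^2}\frac{(|k|^2+\pi^2n^2)^{-s}}{(2\pi)^2}dk=\frac{(\pi n)^{2-2s}}{4\pi(s-1)} .$$

### Tilted plates

We use tilt invariance, as in [BEJK]. Take $g_1=\sigma\,\mathbf p\cdot y$ and $g_2=g_1+\eta$. These are parallel planes at distance $\eta/J$, where $J=(1+\sigma^2|\mathbf p|^2)^{1/2}$. So $R(\sigma)=J\ell_0(\eta/J)$. It follows that $\ell_2=\frac12(\ell_0-\eta\ell_0')$, and hence
$$\hat\ell_2=(\tfrac32-s)A(s).$$

### A conformally perturbed strip

It remains to show that $\hat\ell_4=B$. For small $\tau$ and small $\sigma>0$, map the strip $\{\xi=\xi_1+i\xi_2:0<\xi_2<\eta\}$ by
$$\Phi(\xi)=\int_0^\xi e^{\tau\cos\sigma\xi'}d\xi' .$$
The image is a periodic region $\{0<z<h(x_1)\}$. Its quotient by one period is an annulus. We take the product of this annulus with a long circle in the $x_2$ direction.

On this product, the trace with $\Pi_1-\Pi_0$ is the trace on 1-forms tangent to the annulus. The annulus has Euler characteristic zero, so the Hodge decomposition makes this the sum of the Dirichlet and Neumann traces. The formula for $B$ is additive in the same way. It therefore suffices to treat $\nu=1$ and $\iota=\pm1$.

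Let $P_0=-\Delta$ on the periodic strip, with the given boundary condition. The Laplacian of the annulus is unitarily equivalent to
$$P_\tau=e^{-\tau\omega}P_0e^{-\tau\omega},\qquad\omega=\cos(\sigma\xi_1)\cosh(\sigma\xi_2).$$
The trace of $\varphi(\sqrt{-\Delta})$ per unit length in $\xi_1$ and $x_2$ is
$$T(\tau,\sigma)=\frac\sigma{2\pi}\operatorname{Tr}f(P_\tau),\qquad f(\lambda)=\int_{\mathbb R}\varphi(\sqrt{\lambda+k^2})\frac{dk}{2\pi}.$$
We compute the coefficient of $\tau^2\sigma^2$ in $T$ in two ways, at fixed $\eta$.

*First computation.* The profile $h$ is a smooth function of $(\sigma x_1,\sigma,\tau)$. By Lemma 1, the expansion (10) for $F$ at $r=1$, and integration by parts,
$$T=\operatorname{mean}_{\xi_1}\Big[\big(\ell_0^F(h)+\ell_4^F(h)\,h'(x_1)^2\big)\frac{dx_1}{d\xi_1}\Big]+O(\sigma^4).$$
This also holds after two $\tau$-derivatives. On the upper boundary, modulo $O(\tau^3)$ and $\tau^2$ terms of mean zero,
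$$h=\eta+\tau\frac{\sinh\sigma\eta}\sigma\cos\sigma\xi_1+\frac{\tau^2\eta}4,\qquad\frac{dx_1}{d\xi_1}=1+\tau\cosh(\sigma\eta)\cos\sigma\xi_1+\frac{\tau^2}4 .$$
So the coefficient of $\tau^2\sigma^2$ is
$$\tfrac12\eta^2\ell_4^F+\tfrac1{12}\eta^4(\ell_0^F)''+\tfrac13\eta^3(\ell_0^F)'.\tag{19}$$

*Second computation.* Put $g(\lambda)=\lambda f'(\lambda)$. Then $\partial_\tau\operatorname{Tr}f(P_\tau)=-2\operatorname{Tr}\omega g(P_\tau)$. Differentiating again in an eigenbasis of $P_0$, the coefficient of $\tau^2$ in the trace is
$$\sum_{i,j}|\omega_{ij}|^2(\lambda_i+\lambda_j)\frac{g(\lambda_i)-g(\lambda_j)}{\lambda_i-\lambda_j}.$$

The eigenfunctions are $e^{ik\xi_1}e_n(\xi_2)$, where $e_n$ is a sine or a cosine. Multiplication by $\omega$ shifts $k$ by $\pm\sigma$, with matrix elements $\frac12c_{nn'}$, where $c_{nn'}=\langle e_n,\cosh(\sigma\xi_2)e_{n'}\rangle$. Uniformly in $n$,
$$\sum_{n'\ne n}c_{nn'}^2=O(\sigma^4),\qquad c_{nn}^2=1+\sigma^2\eta^2m_n+O(\sigma^4).$$
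Here $m_0=\frac13$, and $m_n=\frac13-\frac\iota{2\pi^2n^2}$ for $n\ge1$.

The factor multiplying $|\omega_{ij}|^2$ is $O(\langle\min(\lambda_i,\lambda_j)\rangle^{-10})$. So the terms with $n\neq n'$ contribute $O(\sigma^4)$ to $T$. In the remaining terms write the momenta as $k\pm\sigma/2$. By Poisson summation, the sum over $k$ may be replaced by an integral, with error $O(\sigma^4)$.

Put $\lambda=k^2+\pi^2n^2/\eta^2$. The two eigenvalues are then $\lambda+\sigma^2/4\pm k\sigma$. Taylor expansion shows that (19) equals
$$\sum_n\int_{\mathbb R}\Big(\eta^2m_n\,\lambda g'+\tfrac14(\lambda g')'+\tfrac16k^2\lambda g'''\Big)\frac{dk}{2\pi}.\tag{20}$$

*Comparison.* Divide (19) and (20) by $\eta^2$, and apply (16) with $\frac32<\operatorname{Re}s<2$. The term $n=0$ is a sum of powers of $\eta$ and drops out.

By scaling and (2), the effect on the rest of (20) is to set $\eta=1$ and to replace $f$ by $\int(\lambda+k^2)^{-s}dk/2\pi$. This function is a constant times $\lambda^{-p}$, where $p=s-\frac12$. For it,
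$$\lambda g'=p^2f,\qquad(\lambda g')'=-p^3f/\lambda,\qquad\lambda g'''=p^2(p+1)(p+2)f/\lambda^2,$$
$$\int f\,\frac{dk}{2\pi}=\psi_n,\qquad\int\frac f\lambda\,\frac{dk}{2\pi}=\frac{2p-1}{2p}\,\frac{\psi_n}{\pi^2n^2}=2(p+1)\int\frac{k^2f}{\lambda^2}\,\frac{dk}{2\pi}.$$
In (19), $\eta\partial_\eta$ becomes multiplication by $2p-1$. We obtain
$$\frac{\hat\ell_4}2+\frac{(2p-1)(p+1)}6A=\frac{p^2}3A-\Big(\frac{\iota p^2}2+\frac{p(p-1)(2p-1)}{12}\Big)\sum_{n\ge1}\frac{\psi_n}{\pi^2n^2}.$$
This says that $\hat\ell_4=B(s)$, and the identity continues analytically to $-1<\operatorname{Re}s<0$.

Together with (17) and Lemma 8, this proves Theorem A. ∎

## 7. Proof of Theorem B

Put $s=-\frac12$. Since $\zeta_R(-3)=\frac1{120}$ and $\zeta_R(-1)=-\frac1{12}$, we have $A=-\nu\pi^2/720$ and $B=\beta A$. Since $\Gamma(-\frac12)=-2\sqrt\pi$, we have $\frac12Z(-\frac12)=-b$. Theorem A becomes
$$E=-\frac{\nu\pi^2}{1440}\int_{|x|<x_*}\frac{1+\beta|\nabla h|^2+2\nabla f_1\!\cdot\!\nabla f_2}{h^3}\,dx-\frac b{\sqrt\varepsilon}+O\Big(\log\frac1\varepsilon\Big).$$

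Write $h^{-3}=\frac12\int_0^\infty\tau^2e^{-\tau\varepsilon}e^{-\tau(f_2-f_1)}d\tau$. As $\tau\to\infty$, Laplace's method gives
$$\int_{|x|<x_*}e^{-\tau(f_2-f_1)}\big(1+\beta|\nabla h|^2+2\nabla f_1\!\cdot\!\nabla f_2\big)dx=\frac{2\pi}{\tau\sqrt{\det Q}}\Big(1+\frac a\tau+O(\tau^{-2})\Big).$$
Here we used $\mathbb E|QX|^2=\operatorname{tr}Q$ and $\mathbb E[Q_1X\cdot Q_2X]=\operatorname{tr}(Q_1Q^{-1}Q_2)$.

Integrating in $\tau$, the integral in the formula for $E$ equals
$$\frac{\pi}{\sqrt{\det Q}}\Big(\frac1{\varepsilon^2}+\frac a\varepsilon\Big)+O\Big(\log\frac1\varepsilon\Big).$$
The last error becomes $O(1)$ after applying $\varepsilon\partial_\varepsilon$. This proves the expansions of the energy and the force. The positivity of $b$ follows from Lemma 8. ∎
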